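# Remainder bounds to all orders for the equation of state of the hydrogen gas in the Saha regime

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the pressure of the quantum electron–proton gas equals a finite sum of screened cluster graphs, up to any prescribed power of the activity. In the Saha regime we assume the stability hypothesis that underlies the rigorous derivations of Saha's law. At fixed temperature no hypothesis is needed. We evaluate the graphs up to a relative error of essentially $\exp(-\tfrac32\beta|E_H|)$. With the accepted binding energies, this justifies the five known corrections to Saha theory and adds seven more. The main tool is an external charge chosen to maximize the partition function, which gives Gaussian domination without charge symmetry.

## 1 Introduction

The equation of state of dilute hydrogen is known mostly from formal series. At fixed temperature these are the virial expansions [4, 5]. In the Saha regime, where atoms and free charges coexist, they take the form of the scaled low-temperature (SLT) expansion reviewed by Alastuey and Ballenegger [1] and derived in [2]. Five corrections were computed there, the last of relative size $e^{-\beta|E_H|}$, where $E_H$ is the ground-state energy of the atom. A formal screened series for the pressure itself was given later in [3]. These derivations do not bound the sum of the discarded graphs.

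The rigorous results stop at the ideal terms. Lebowitz and Peña treated fixed temperature [6]. The atomic and molecular limits are due to Fefferman [7], Conlon, Lieb and Yau [8], Macris and Martin [9], and Graf and Schenker [10]. Brydges and Martin list the lowest corrections to these limits as an open problem [11]. The Debye–Hückel law has been proved for classical charges [12], but we know of no proof for quantum electrons and protons.

We obtain three results.

- Theorem 1 (Section 3) gives the pressure to every order in the activity $z$, with a remainder bound.
- Theorem 2 (Section 4) evaluates it with an error $O(z^{5/2-\eta})$, for arbitrarily small $\eta>0$.
- Corollary 3 gives the pressure as a function of density in the Saha regime. The remainder decays at any rate below $\frac32|E_H|\simeq20.4$ eV, whereas the formal terms of [1] end at 13.6 eV.

The obstacle is that the sine-Gordon weight of the quantum gas is complex. The Gaussian domination of Fröhlich and Park [13], which needs charge symmetry, is therefore unavailable. We add the external charge that maximizes the partition function. Domination then follows from maximality and an entropy inequality. Integration by parts generates the expansion, and the expansion shows that the added charge is negligible.

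Several ingredients are borrowed. Maximizing over an external field is familiar from reflection positivity [14]. Deriving asymptotic series from a priori bounds and integration by parts follows [15]. A cluster expansion for quantum matter with short-range forces goes back to [16]; we prove a version that keeps the sharp stability constant.

## 2 The hydrogen gas in the Saha regime

### 2.1 The physical picture

Set $\hbar=e=1$. Protons and electrons are spin-½ fermions with charges $e_i=\pm1$. Write $\mathbf N=(N_p,N_e)$, $N=N_p+N_e$, $Q=N_p-N_e$ and $\sigma=\sum_ie_i\delta_{x_i}$. The Hamiltonian is
$$H=T+V[v],\qquad V[g]=\sum_{i<j}e_ie_j\,g(x_i-x_j),\qquad v(x)=1/|x|,$$
where $T$ is the kinetic energy. Let $E_{\mathbf N}$ be the bottom of its spectrum in the sector $\mathbf N$.

The infinite-volume pressure $P$, with Dirichlet walls, exists and depends on the chemical potentials only through $z=e^{\beta(\mu_p+\mu_e)/2}$ [17]. We parametrize their difference by $\nu\in[-1,1]$, in such a way that the ideal proton and electron densities are $ne^{\pm\nu}$, with
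$$n=2z(m_pm_e)^{3/4}(2\pi\beta)^{-3/2}.$$
The proton density is $\rho=\frac12z\partial_z\beta P$; either one-sided derivative may be used.

### 2.2 The scaled limit

Fix $\beta_0>0$ and constants $I\ge|E_H|$ and $E_*\in[|E_H|/2,I)$ such that
$$E_{\mathbf N}\ge-E_*(N-1)\qquad(N\ge3).\tag{S}$$
We study the limit
$$z\to0,\qquad \beta\ge\beta_0,\qquad z\le Ce^{-\beta I}.\tag{1}$$

For large $I$, (S) is the stability of matter theorem [18]. Our results are then unconditional, and (1) includes $z\to0$ at any fixed temperature.

For $I=|E_H|$, (S) is Fefferman's hypothesis [7, 9], which to our knowledge is unproved. In that case (1) includes the Saha regime, where $\beta\to\infty$ with $\gamma=n/\rho^*$ in a compact subset of $(0,\infty)$. Here
$$\rho^*=\tfrac12(m/2\pi\beta)^{3/2}e^{\beta E_H},$$
and $m$ is the reduced mass. Saha's law reads
$$\beta P_{Saha}=\rho+\rho^*\gamma_S,\qquad\gamma_S=\sqrt{1+2\rho/\rho^*}-1.$$

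Fix $E'\in(E_*,I)$ and put $c_0=1-E'/I$, so that $ze^{\beta E'}\le Cz^{c_0}$. Constants $C,c>0$ do not depend on $z,\beta,\nu$. We write $X\lesssim Y$ for $|X|\le C(\ln1/z)^CY$; in particular $\beta\lesssim1$. A quantity is $O(z^\infty)$ if it is smaller than every power of $z$.

## 3 Construction of the expansion

### 3.1 Separation of short and long distances

Let $\psi$ be smooth, radial, nonnegative, positive definite and supported in the unit ball, with $\int_0^\infty\psi(r)dr=1$. Following [19], put
$$v_{a,b}(x)=\int_a^b\psi(x/t)\frac{dt}{t^2},\qquad \hat v_{a,b}(k)=\int_a^bt\,\hat\psi(tk)\,dt\ge0 .$$
Then $v_{0,\infty}=v$, and $v_r:=v_{0,r}$ has range $r$. Write $g(\sigma,\sigma')=\iint g(x-x')\sigma(dx)\sigma'(dx')$. The operators
$$K_r=T+V[v_r]-\psi(0)N/2r$$
increase to $H$, because $K_{r'}-K_r=\frac12v_{r,r'}(\sigma,\sigma)$. Define also
$$\hat g_0=(1+k^2)^{-2},\qquad J=g_0(\sigma,\sigma),\qquad\mathcal R=T+N+J.$$
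On a torus, all pair potentials are periodized.

We use sliding localization [20]. Let $\chi$ equal 1 on a cube of side $b-a$, vanish outside the concentric cube of side $b+a$, vary smoothly on the scale $a$, and satisfy $\sum_{j\in\mathbb Z^3}\chi^2(x-jb)=1$. It defines two one-particle isometries:

- *cutting*, $u\mapsto(\chi(\cdot-jb)u)_j$, from $\mathbb R^3$ to noninteracting copies of a cube;
- *unfolding*, $u\mapsto\chi u$, from the torus of side $b$ to $\mathbb R^3$.

After averaging over translations of $\chi$, both pull $T$ back to $T+O(N/a^2)$ and $V[g]$ back to $V[hg]$, where
$$h(x)=b^{-3}\int\chi^2(y)\chi^2(x+y)\,dy.$$
This function is even and positive definite, and $1-h(0)=O(a/b)$. For $1\le r\le a$, the potential $(h-h(0))v_r$ vanishes linearly at the origin, and its Fourier transform is bounded by $Cr^4a^{-2}\hat g_0$. Hence $K_r$ is pulled back to
$$h(0)K_r+O(r^4/a^2+a/b)\,\mathcal R.\tag{2}$$

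**Lemma 1.** *There is $r_0$ such that $K_r\ge-E'N+c\mathcal R$ for $r\ge r_0$, in $\mathbb R^3$ and on every sufficiently large torus of side greater than $r$.*

*Proof.* Yukawa matter is stable: $T/2+V[e^{-\lambda|x|}/|x|]\ge-CN$ [20]. For large $\lambda$ we have $\hat v_1-4\pi/(k^2+\lambda^2)\ge c\hat g_0$. Therefore
$$K_r\ge K_1\ge c\mathcal R-CN\qquad(r\ge1).\tag{3}$$
So $e(r)=\inf_{\mathbf N}\inf\operatorname{spec}K_r/N$ increases to a finite limit. We show that this limit is at least $-E_*$.

By (S) and scaling, $T+V[v]/h(0)\ge-E_*N/h(0)^2$. Cut this inequality, with $a/b$ fixed. The potential $g=hv/h(0)-v_b$ satisfies $g(0)=O(1/b)$ and $|\hat g|\le Cb^2(1+b^2k^2)^{-2}$. For $b\ge2r$ and $|k|\le c/r$ we have $\hat v_{r,b}\ge c\min(b^2,k^{-2})$. Thus $|\hat g|\le C\hat v_{r,b}+C_rb^{-2}\hat g_0$ for all $k$, and
$$-E_*N/h(0)^2\le K_b+C(K_b-K_r)+C_r\mathcal R/b.$$
Evaluate this in near-minimizers of $K_b/N$ and use (3). The result is
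$$-E_*/h(0)^2\le e(b)+C\,(e(b)-e(r))+C_r/b.$$
Let $b\to\infty$, then $r\to\infty$, then $a/b\to0$. This proves the claim.

A convex combination with (3) now gives the lemma in $\mathbb R^3$, even with a constant below $E'$. For the torus, unfold this inequality at $r=r_0$, with $a=\sqrt b$, and use (2) and $\widehat{hg_0}\ge\hat g_0/2$. Larger $r$ follow by monotonicity. ∎

Given an accuracy $\omega\geq1$ and $0<\eta\le c_0/12$, choose
$$\ell\asymp z^{-\eta},\qquad R=z^{-\omega-1},\qquad L\in\ell\,\mathbb N\cap[R^4,R^4+\ell).$$
Put $w=v_{\ell,R}$ and $\vartheta=\ell^3z^{c_0}\le Cz^{3c_0/4}$. Until Section 3.5 we work on the torus of side $L$, divided into cubes $\Delta$ of side $\ell$.

### 3.2 The cluster representation

A *trajectory* $\xi=(\xi_s)_{0\le s\le\beta}$ is a periodic motion of finitely many particles. We identify $\xi_s$ with its charge distribution. The product of two measures on trajectories is defined by superposing the trajectories.

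The Feynman–Kac formula represents $\operatorname{Tr}_{\mathbf N}e^{-\beta(K_\ell-\mu\cdot\mathbf N)}$ by a signed measure $Z_{\mathbf N}$. Let $Z=\sum Z_{\mathbf N}$. Its logarithm, as a formal series in the activities, is $M=\sum M_{\mathbf N}$.

The total variation of these measures ignores the Pauli principle, so we use a smaller norm. The following measures are called *elementary*:

1. a unit mass on one trajectory;
2. the Feynman–Kac measure of $\operatorname{Tr}\prod_jO_je^{-\tau_jA_j}$ with $\sum\tau_j=\beta$, where
   - each $O_j$ is a function of the configuration with $|O_j|\le1$,
   - $A_j=e^{F_j}K_\ell e^{-F_j}+\text{const}$, with $F_j$ Lipschitz and Dirichlet conditions on a union of cubes,
   - $\operatorname{Tr}e^{-\beta\operatorname{Re}A_j}\le1$;
3. finite products of these.

Let $\|\lambda\|$ be the infimum of the total absolute weight needed to write $\lambda$ as a complex mixture of elementary measures. It is submultiplicative and is at most the total variation. It also bounds the total mass, by Hölder's inequality and the standard Schatten-norm bound
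$$\|e^{-\tau A}\|_p\le\|e^{-\tau\operatorname{Re}A}\|_p.\tag{4}$$

A function of several trajectories has *size* at most $C$ if it is a mixture, of total weight at most $C$, of products of factors bounded by 1, each depending on one trajectory at one time. Such factors can be absorbed into the $O_j$. Multiplication by the function therefore costs at most $C$ in any estimate by the norms $\|\cdot\|$.

Let $M_{\mathbf N,X}$ be the restriction of $M_{\mathbf N}$ to trajectories that visit exactly the set $X$ of cubes.

**Lemma 2.** *$M_{\mathbf N,X}$ vanishes unless $X$ is connected, and*
$$\sum_{X\ni\Delta}\sum_{\mathbf N}\vartheta^{-N/2}\|M_{\mathbf N,X}\|\le1.\tag{5}$$
*For bounded $N$, $\|M_{\mathbf N,X}\|$ is $O(z^\infty)$ if $|X|>27N$. Otherwise it is at most $C\ell^{3N}z^Ne^{-\beta E_{\mathbf N}}$. It is also at most $Cz\ell^3$, with an extra factor $\vartheta$ unless $N=1$ or $\mathbf N=(1,1)$.*

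*Proof.* Let $Z[X]$ be the restriction of $Z$ to trajectories visiting exactly $X$. Since $v_\ell$ has range $\ell$, $Z[X]$ factorizes over the connected components of $X$. So $Z$ is a gas of mutually non-touching polymers. Moreover
$$Z[X]=\sum_{Y\subset X}(-1)^{|X\setminus Y|}Z_Y,$$
where $Z_Y$ has Dirichlet conditions on $Y$. By Lemma 1, the $N$-particle part of $Z[X]$ has norm at most $2^{|X|}(C|X|\vartheta)^N/N!$. The terms with $N\ge|X|/54$ thus contribute at most $(C\vartheta^{1/108})^{|X|}$ to $\sum\vartheta^{-N/2}\|Z_{\mathbf N}[X]\|$.

Now let $N<|X|/54$. Fix the set of cubes occupied at time zero, which costs a factor $2^{|X|}$. At least $|X|/2$ cubes of $X$ touch none of them; call these *far*. Divide $[0,\beta]$ into $n_0=2\lceil L^{10}\rceil$ equal slices.

Suppose first that every far cube $\Delta$ has a particle within $\ell/2$ at the end of some slice. Fix the first such slice $j_\Delta$ for each far cube; there are at most $n_0$ choices per cube. These conditions are projections $O_j$. As in the Combes–Thomas method [21], conjugate slice $j$ by
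$$F_j=\sum_i\sum_{\Delta:\,j_\Delta\ge j}\ell^{-1/2}\min\{\ell/2,\ (\ell-\operatorname{dist}(x_i,\Delta))_+\}.$$
This lowers the real part of $K_\ell$ by at most $CN/\ell$. The initial configuration has $F_1=0$. Between consecutive slices there appears the factor $e^{F_{j+1}-F_j}O_j$, which gains $e^{-\sqrt\ell/2}$ for each cube with $j_\Delta=j$. The earlier bound is therefore multiplied by
$$C^N2^{|X|}\big(n_0e^{-\sqrt\ell/2}\big)^{|X|/2},$$
and $n_0e^{-\sqrt\ell/2}=O(z^\infty)$.

On the remaining trajectories, some particle moves by $\ell/2$ within one slice. Without any statistics, $T/2+2V[v_\ell]\ge-CN^3$. The Cauchy–Schwarz inequality and the Brownian tail bound show that these trajectories have total variation at most
$$(CL^3)^Ne^{C\beta N^3}n_0\,e^{-c\ell^2n_0/\beta}\le\vartheta^{N+|X|},\tag{6}$$
where we used $N\le|X|\le L^3$.

Altogether, $a(X):=\sum_{\mathbf N}\vartheta^{-N/2}\|Z_{\mathbf N}[X]\|\le(C\vartheta^{1/108})^{|X|}$. The Kotecký–Preiss theorem [22] states that, if $\sum_{X\text{ touching }X'}a(X)e^{|X|}\le|X'|$ for all $X'$, then the cluster terms of the logarithm that touch a given cube have absolute sum at most 1. This gives (5).

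For bounded $N$ and $|X|>27N$, some particle moves by $\ell$. The left side of (6), with $n_0=2$, then gives $O(z^\infty)$.

For $|X|\le27N$, $M_{\mathbf N,X}$ is a finite combination of products of the $Z_Y$. We use $K_\ell\ge H-C/\ell$ and
$$\operatorname{Tr}_{\mathbf N,Y}e^{-\beta H}\le e^{-(\beta-\beta_0)E_{\mathbf N}}\operatorname{Tr}_{\mathbf N,Y}e^{-\beta_0H}\le C\ell^{3N}e^{-\beta E_{\mathbf N}}.$$
For $\mathbf N=(1,1)$, separating the ground state improves this to $C\ell^3e^{\beta|E_H|}+C\ell^6e^{\beta|E_H|/4}$. The stated bounds follow from (S) and (1). ∎

### 3.3 The optimal external charge

For a real signed measure $f$, define
$$\mathcal H_f=K_\ell-\mu\cdot\mathbf N+\tfrac12w(\sigma+f,\sigma+f),\qquad \Phi=L^{-3}\sup_f\ln\operatorname{Tr}e^{-\beta\mathcal H_f}.$$
Thus $\mathcal H_0=K_R-\mu\cdot\mathbf N$. Lemma 1 gives $\mathcal H_f\ge c\mathcal R$, so $0\le\Phi\le C$. Comparison with the trace at $\beta/2$ gives
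$$\langle\mathcal R\rangle\le CL^3\tag{7}$$
in the Gibbs state of $\mathcal H_f$, whenever the trace is at least 1.

By the Gibbs principle, replacing $f$ by $-\langle\sigma\rangle$ does not decrease the trace. By (7), we may therefore restrict $f$ to a weakly compact set, so a maximizer exists. Fix any maximizer. It satisfies
$$w*(f+\langle\sigma\rangle)=0.\tag{8}$$

Let $\phi$ be the centred Gaussian field with covariance
$$\mathbb E\,\phi(\xi)\phi(\xi')=\mathsf w(\xi,\xi')=\int_0^\beta w(\xi_s,\xi'_s)\,ds.$$
A static charge is regarded as a constant trajectory. Write $\lambda(\phi)=\int\lambda(d\xi)e^{i\phi(\xi)}$ and
$$\langle F\rangle=e^{-L^3\Phi}\sum_{\mathbf N}\mathbb E\big[F\,e^{i\phi(f)}Z_{\mathbf N}(\phi)\big].$$
Then $\langle1\rangle=1$. The mean charge density does not depend on imaginary time, so (8) says that $\langle\phi(\xi)\rangle=0$ for every $\xi$.

**Lemma 3 (Gaussian domination).** *Let $\zeta$ be a complex linear combination of trajectories $\xi_1,\dots,\xi_p$ and fixed charges. Then*
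$$\Big|\Big\langle\int\prod_j\lambda_j(d\xi_j)\,e^{i\phi(\zeta)}\Big\rangle\Big|\le\prod_j\|\lambda_j\|\;\exp\Big(\frac\beta2\sup w(\operatorname{Im}\zeta_s,\operatorname{Im}\zeta_s)\Big).$$

*Proof.* We may take the $\lambda_j$ elementary. After the Gaussian integration, the numerator is a time-ordered trace over the gas and an auxiliary system with configuration $x$. Its generator is $A_s+\mathcal H_{f+\zeta_s(x)}$, and contractions are inserted at finitely many times. The real part of the generator is
$$\operatorname{Re}A_s+\mathcal H_{f+\operatorname{Re}\zeta_s(x)}-\tfrac12w(\operatorname{Im}\zeta_s,\operatorname{Im}\zeta_s).$$
Approximate fixed trajectories by step functions, and apply Hölder's inequality and (4). It then suffices to prove, for self-adjoint $A$ and real $g(x)$, that
$$\operatorname{Tr}e^{-\beta(A+\mathcal H_{g(x)})}\le\operatorname{Tr}e^{-\beta A}\,\sup_g\operatorname{Tr}e^{-\beta\mathcal H_g}.\tag{9}$$

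Let $\Gamma$ be the Gibbs state on the left, and $\Gamma_1$ its auxiliary marginal. A measurement of $x$ has a law $p(dx)$ and leaves the gas in states $\Gamma_x$. Mutual information cannot increase under this measurement, so
$$S(\Gamma)\le S(\Gamma_1)+\int p(dx)\,S(\Gamma_x).$$
The energy of $\Gamma$ is $\operatorname{Tr}A\Gamma_1+\int p(dx)\operatorname{Tr}\mathcal H_{g(x)}\Gamma_x$. The Gibbs principle, applied to $\Gamma_1$ and to each $\Gamma_x$, gives (9). The supremum in (9) is $e^{L^3\Phi}$, which cancels the normalization. ∎

Since $|w|\le C/\ell$, Cauchy's estimate on circles of radius $(\ell/\beta)^{1/2}$ gives the following consequence. *Each further factor $\phi(\xi)$, where $\xi$ is a bounded combination of fixed charges and trajectories with boundedly many particles, costs $\lesssim\ell^{-1/2}$.*

### 3.4 Screened graphs and their behaviour in the scaled limit

Fix an integer $N_0$. Let $\Delta_y$ be the cube centred at $y$ in a suitably translated lattice, and put
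$$\mathsf m_y=\ell^{-3}\sum_{N\le N_0}\ \sum_{X\ni\Delta_y,\ |X|\le27N}|X|^{-1}M_{\mathbf N,X}.$$
These few-body measures are translates of one another and live within $C\ell$ of $y$. Lemma 2 and an average over lattice translations give
$$M=\int\mathsf m_y\,dy+M^>,\qquad\|\mathsf m_y\|\lesssim z,\qquad\sum N\|M^>_{\mathbf N}\|\lesssim L^3\vartheta^{N_0/2}.\tag{10}$$

Define
$$q=\int\mathsf m_0(d\xi)\,Q^2e^{-\mathsf w(\xi,\xi)/2}=2n\cosh\nu\,(1+o(1)),$$
$$\kappa^2=4\pi\beta q,\qquad \hat w_\kappa=\frac{\hat w}{1+\beta q\hat w}.$$
With $\bar\xi$ the time average of $\xi_s$, the screened line is
$$W(\xi,\xi')=\mathsf w(\xi,\xi')+\beta\,(w_\kappa-w)(\bar\xi,\bar\xi').$$
The vertices are the monomials in $\phi$ of
$$\int dy\Big[\mathsf m_y(\phi)+\frac q2\phi(\delta_y)^2\Big].$$
We call the last term the *mass vertex*. A *bridge* is a line whose removal disconnects a graph. Let
$$\mathcal P=-\frac1{2L^3}\sum_k\ln\big(1+\beta q\hat w(k)\big)+\frac1{L^3}\sum_G\operatorname{val}(G).\tag{11}$$
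The second sum runs over the connected vacuum Feynman graphs with no bridge and at most $\mathcal L_0$ lines, with their usual symmetry factors. Self-lines and the graph without lines are included.

**Theorem 1.** *Assume (S). For every $\omega$ and $\eta$ as above, there are $N_0$, independent of $\eta$, and $\mathcal L_0$ such that, uniformly in the limit (1),*
$$\beta P=\min_{|\nu|\le1}\mathcal P+O(z^\omega).$$

To estimate graphs, split each leg of a vertex at $y$ into a *monopole* $Q\delta_y$ and a *neutral* part $\xi-Q\delta_y$.

**Lemma 4.** *A line with $j\in\{0,1,2\}$ neutral ends, between vertices at distance $r$, has size*
$$\lesssim G_j(r)=\ell^j(\ell+r)^{-1-j}(1+\kappa r)^{j-2}.$$

*Proof.* We have $|\nabla^iw|\le C(\ell+r)^{-1-i}$, and
$$|\nabla^iw_\kappa|\le C(\ell+r)^{-1-i}(1+\kappa r)^{-4}.\tag{12}$$
To obtain (12), decompose into dyadic shells in $k$ and integrate by parts. For $|k|\ge\kappa$, the derivatives of order $i$ of $\hat w_\kappa$ are $O(|k|^{-2-i})$ and decay rapidly in $\ell k$. For $|k|\le2\kappa$, those of $\hat w_\kappa-1/\beta q$ are $O(\kappa^{-4}(|k|+1/R)^{2-i})$. Summing the shells gives (12), and periodization preserves it.

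The function $\mathsf w(\xi,\xi')-\beta w(\bar\xi,\bar\xi')$ vanishes if either leg is static. Hence only $w_\kappa$ enters when $j\le1$. Each neutral end replaces the kernel by a difference over a distance $C\ell$, that is, by $\ell$ times a derivative. Finally, multiply the kernel by smooth cutoffs on the scale $\ell$ around both vertices and expand it in a Fourier series. This writes it as a mixture of products with the stated weight. ∎

In particular,
$$\|G_j\|_\infty\le1/\ell,\qquad z\|G_0\|_1\lesssim1,\qquad z\|G_1\|_1+z\|G_2\|_1\lesssim1/\ell.\tag{13}$$

**Lemma 5.** *For $N_0$ and $\mathcal L_0$ large enough, every maximizer $f$ satisfies*
$$\langle N\rangle=L^3z\partial_z\mathcal P+O(L^{-5}),\qquad\langle\hat\sigma(k)\rangle=\delta_{k0}\,L^3\partial_\nu\mathcal P+O(L^{-5}),$$
*uniformly in $k$. The derivatives are taken at fixed $\ell,R,L$.*

*Proof. Recursion.* Let $D_\xi$ be the derivation with $D_\xi\phi(\xi')=W(\xi,\xi')$, and put $U=M(\phi)+\frac q2\int\phi(\delta_y)^2dy$. Integrate by parts in the direction $\xi-\beta q\,w_\kappa*\bar\xi$, and use $D_\xi Z=Z\,D_\xi M$. The latter holds coefficientwise, and the sums converge absolutely by Lemmas 2 and 3. For a polynomial $F$ we obtain
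$$\langle\phi(\xi)F\rangle=\langle D_\xi F\rangle+\langle F\,(D_\xi U+iW(\xi,f))\rangle .$$
The case $F=1$ eliminates $f$, because $\langle\phi(\xi)\rangle=0$. Therefore
$$\langle\phi(\xi)F\rangle=\langle D_\xi F\rangle+\langle F\,D_\xi U\rangle-\langle F\rangle\langle D_\xi U\rangle.\tag{14}$$

The averages to be computed equal $\langle\int M(d\xi)\,O(\xi)e^{i\phi(\xi)}\rangle$, with $O=N$ or $O=\hat\xi_0(k)$. Call this vertex the root. In the root and in each $D_\xi U$, insert (10) and replace the exponential by a Taylor polynomial of high degree. Set aside the terms containing $M^>$ or a Taylor remainder. Apply (14) repeatedly to the other terms.

Each step adds one line. A new vertex with a single leg cancels in (14). After $\mathcal L_0+1$ steps, every term is either a closed graph with at most $\mathcal L_0$ lines, or a connected graph with $\mathcal L_0+1$ lines. The latter may have open legs inside one or several averages.

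*Estimate.* Combine the mass vertex with the two-leg part of $\mathsf m_y$. Every resulting term either has a neutral leg or has the coefficient $q-\int\mathsf m_0Q^2\lesssim z/\ell$.

Consider a graph with $\mathcal L$ lines, $n_\circ$ independent loops and $d$ open legs, and choose a spanning tree. Let $n_+$ count the tree lines with a neutral end and the vertices with the small coefficient. Lemma 4 factorizes the lines, and Lemma 3 bounds the averages. Integrating along the tree with (13) gives the bound
$$\lesssim L^3z\,\ell^{-n_\circ-d/2-n_+}.$$
Let $p_2$ and $p_3$ count the non-root vertices with two legs and with more than two legs. Then $\mathcal L=p_2+p_3+n_\circ$. Counting all legs gives $p_3\le2n_\circ+d$, and counting neutral legs gives $p_2\le2n_++2n_\circ+d$. Hence the graph is
$$\lesssim L^3z\,\ell^{-\mathcal L/5}.\tag{15}$$

A Taylor remainder has arbitrarily many open legs, each costing $\ell^{-1/2}$. A line ending on $M^>$ has size $\lesssim N$, by its Fourier series on the torus. Terms containing $M^>$ are therefore $\lesssim L^6\vartheta^{N_0/2}$. All discarded terms are $O(L^{-5})$ for suitable truncation orders.

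*Identification.* Consider the formal perturbation series with a linear counterterm enforcing $\langle\phi\rangle=0$. It is the sum of the graphs without tadpoles. It obeys (14), which determines it line by line. The closed terms above are therefore the bridgeless graphs with a marked root. By translation invariance they vanish for $O=\hat\xi_0(k)$, $k\neq0$. For $O=N$ and $O=Q$ they are the derivatives of $L^3\mathcal P$ with respect to $\ln z$ and $\nu$ at fixed $q$.

It remains to differentiate in $q$. Since
$$\partial_qW(\xi,\xi')=-\int W(\xi,\delta_y)W(\delta_y,\xi')\,dy,$$
differentiating a line cancels differentiating a mass vertex. The derivative of the logarithm in (11) cancels the mass vertex with one self-line. Only graphs with $\mathcal L_0+1$ lines remain. The derivatives of $q$ are $\lesssim z$, so (15) applies with the marked vertex as root. ∎

A derivative in $\ln z$ or $\nu$ multiplies a vertex by a bounded number, or inserts a vertex of weight $\lesssim z$. Hence all such derivatives of $\mathcal P$ are $\lesssim z$. Those of the logarithm and of the graphs with a loop are $\lesssim z/\ell$. By Lemma 2, $\mathcal P$ is thus $2n\cosh\nu$ plus a constant, up to $o(n)$ in $C^2[-1,1]$. It has a unique interior minimizer $\nu_0$, and $\partial_\nu^2\mathcal P\ge n$.

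### 3.5 Return to the Coulomb gas

*Proof of Theorem 1.* **Integration.** The function $\Phi$ is convex in $\ln z$, with subgradient $\langle N\rangle/L^3$. Lower the activity to $tz$, with $z^\omega\le t\le1$, keeping $\ell,R,L$ fixed. These lengths remain powers of the activity with exponents in a compact range, and $\kappa R\ge1$. All the preceding estimates therefore hold uniformly in $t$. At $t=z^\omega$, both $\mathcal P$ and $\Phi$ are $\lesssim z^{\omega+1}$; for $\Phi$, drop $w$ and use Lemma 2. Integrating Lemma 5 gives
$$\Phi=\mathcal P+O(z^\omega).$$

**Upper bound.** Cut the Coulomb Gibbs state in a large domain $\Lambda$, with $a=R^3$ and $b=L-3a$. Place each piece in its own torus. By (2) and Lemma 1, the sum of the torus operators $\mathcal H_0$ is pulled back to at most $(1+C/R)(H-\mu\cdot\mathbf N)$. Isometries preserve entropy, and $\beta\langle H-\mu\cdot\mathbf N\rangle\le C|\Lambda|$ as in (7). The Gibbs principle gives $\beta P\le\Phi+C/R$ for every $\nu$.

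**Lower bound.** Take $\nu=\nu_0$, and let $\Gamma$ be the Gibbs state of $\mathcal H_f$. By Lemma 5, $\langle\hat\sigma(k)\rangle=O(L^{-5})$ for all $k$. Together with (8), this gives
$$S(\Gamma)-\beta\langle\mathcal H_0\rangle\ge L^3\Phi-1.$$

For $A=\int\cos(kx)\,\sigma(dx)$, the second-order condition at the maximizer bounds the Duhamel variance of $A$ by $L^3/\beta\hat w(k)$. The same holds for the sine. The ordinary variance exceeds the Duhamel variance by at most
$$\tfrac\beta{12}\langle[A,[\mathcal H_f,A]]\rangle\le C\beta k^2\langle N\rangle,$$
by the spectral theorem and $x\coth x\le1+x^2/3$ (compare [23]). Since $\hat w\ge c$ for $|k|\le c/\ell$,
$$\langle|\hat\sigma(k)|^2\rangle\lesssim L^3\qquad(|k|\le c/\ell).\tag{16}$$

Average $\Gamma$ over translations. Then mix in, with weight $O(L^{-5})$, a one-particle state at rest that cancels the mean charge. By concavity of the entropy, this costs $O(1)$ and preserves (7) and (16). The mean charge density now vanishes identically.

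Unfold this state, with $b=L$ and $a=R^3$. By (2) and (7), the energy $K_R$ increases by at most $CL^3/R$. The rest of the Coulomb energy is at most
$$\frac1{2L^3}\sum_k\widehat{hv_{R,\infty}}(k)\,\langle|\hat\sigma(k)|^2\rangle+CL^3/R.$$
The coefficients $\widehat{hv_{R,\infty}}(k)$ are nonnegative and sum to $O(L^3/R)$. For $|k|\ge c/\ell$ they are $O(z^\infty)\hat g_0(k)$, because $hv_{R,\infty}$ is smooth on the scale $R$. By (7) and (16), the whole expression is $\lesssim L^3/R$.

Finally, fill space with independent copies of the unfolded state, in cubes of side $L+2a$. Their mean mutual interaction is zero. The Gibbs principle gives $\beta P\ge\Phi(\nu_0)-O(z^\omega)$. ∎

## 4 Equation of state beyond Saha theory

### 4.1 Evaluation of the graphs

From now on, $w$ and $\mathsf w$ refer to $v_{\ell,\infty}$ in $\mathbb R^3$. Put
$$\tilde{\mathsf m}_y=\mathsf m_ye^{-\mathsf w(\xi,\xi)/2},\qquad q_j=\int\tilde{\mathsf m}_0\,Q^j,\qquad\kappa^2=4\pi\beta q_2,$$
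$$\mathcal B=q_0+\lim_{r\to\infty}\Big\{\frac12\int_{|y|\le r}\!dy\iint\tilde{\mathsf m}_0\tilde{\mathsf m}_y\big(e^{-\mathsf w}-1+\mathsf w\big)-\pi\beta^2q_2^2r+\frac\pi3\beta^3q_3^2\ln r\Big\}.\tag{17}$$
The limit exists, as the proof below shows. It is a polynomial in the activities with few-body coefficients.

**Theorem 2.** *Assume (S), and let $C_E$ be Euler's constant. In the limit (1),*
$$\beta P=\min_{|\nu|\le1}\Big\{\mathcal B+\frac{\kappa^3}{12\pi}+\frac\pi2\beta^3q_2q_4+\frac\pi3\beta^3q_3^2(\ln3\kappa+C_E)\Big\}+O(\ell^Cz^{5/2}),$$
*where the exponent $C$ does not depend on $\eta$.*

*Proof.* Take $\omega$ and $\mathcal L_0$ large, and write $\approx$ for equality up to the stated error. By (15) and the convergence of the exponential series, we may sum all self-lines and all lines of two-vertex graphs. The vertices become $\mathsf m_ye^{-W(\xi,\xi)/2}$.

With $d_\kappa=w_\kappa-w$, we have
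$$d_\kappa(x)=\frac{e^{-\kappa|x|}-1}{|x|}+O(\kappa^2\ell),\qquad |\nabla^id_\kappa|\le C(\ell+|x|)^{-1-i}\min\{1,\kappa(\ell+|x|)\}.\tag{18}$$
In the first formula, the Fourier transform of the error is at most $2\kappa^2\hat v_\ell/k^2$, up to a term of integral $O(1/R)$. The second follows from the dyadic argument used for (12). Hence the new vertices differ from $\tilde{\mathsf m}_y$ by $\lesssim z\kappa$ in norm. In particular, a vertex with exactly two legs, both monopoles, has weight $\lesssim z\kappa$ once the mass vertex is included.

*Three or more vertices.* We use Hepp sectors. Measure lengths in units of $\ell$ and put $\hat\kappa=\kappa\ell$. For each $i\ge0$, let $\pi_i$ be the partition of the $p$ vertices into groups linked by steps of length at most $2^i$. The number of possible sequences $(\pi_i)$ is $\lesssim1$. Each sequence occupies a volume at most $C\prod_i8^{|\pi_i|-1}$, with one vertex fixed.

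A line joining different blocks of $\pi_i$ gains $2^{-1-j}$ at the scales $2^i\le1/\hat\kappa$, and $2^{-3}$ at larger scales. Each vertex weighs $z\ell^3\lesssim\hat\kappa^2\ell$, each line carries $1/\ell$, and there are at least $p$ lines. The graph per unit volume is therefore $\lesssim\ell^{-3}\max_\pi\hat\kappa^{\Omega(\pi)}$, with the integer exponent
$$\Omega(\pi)=3+\sum_{\text{blocks }b}\big(2p_b+p_b^*+d_b/2+j_b-3\big).$$
Here block $b$ has $p_b$ vertices, of which $p_b^*$ have weight $z\kappa$. It has $d_b$ outgoing legs, of which $j_b$ are neutral.

If there is one block, $\Omega\ge6$. Otherwise $d_b\ge2$, since there is no bridge. A block with several vertices then contributes at least 2, and a single vertex contributes at least $1/2$. For $p\ge3$ this gives $\Omega\ge5$. These graphs are $\lesssim\ell^2\kappa^5\approx0$.

*The logarithm and one vertex.* Here we may send $R,L\to\infty$. Indeed, the modes $|k|\le R^{-1/2}$ contribute $\lesssim R^{-1/2}$, and the others form Riemann sums of smooth functions. Write $\int_k=\int d^3k/(2\pi)^3$, $q=q_2$, and
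$$s(k)=\int\tilde{\mathsf m}_0\big(|\hat{\bar\xi}(k)|^2-Q^2\big)\lesssim z\min(1,\ell^2k^2).$$
The mass vertex contributes $\beta qw_\kappa(0)/2$. The other vertex contributes $\int\tilde{\mathsf m}_0e^{-\beta d_\kappa(\bar\xi,\bar\xi)/2}$, where $d_\kappa(\bar\xi,\bar\xi)+\kappa Q^2$ has size $\lesssim\kappa^2\ell$. Together with the logarithm, they give
$$\approx q_0+\frac{\beta^2\kappa^2q_4}8+\int_kF(\beta q\hat w)-\frac\beta2\int_ks\,\hat d_\kappa,\qquad F(x)=\frac{x-\ln(1+x)}2.$$
We now use three facts:

- $\int_kF(\kappa^2/k^2)=\kappa^3/12\pi$;
- $|F'(x)-x/2|\le\min(x,x^2)$ and $0\le\hat v-\hat w\le C\ell^2$;
- $\hat d_\kappa=-\beta q\hat w^2/(1+\beta q\hat w)$.

The contribution becomes
$$\approx q_0+\frac{\kappa^3}{12\pi}+\frac\pi2\beta^3q_2q_4+\frac{\beta^2q^2}4\int(w^2-v^2)\,dx+\frac{\beta^2q}2\int_ks\,\hat w^2.\tag{19}$$

*Two vertices.* Replacing the vertices by $\tilde{\mathsf m}$ costs $\lesssim\ell^Cz^2\kappa$, because $\int G_0^2\lesssim1/\kappa$ and $\int G_0G_1\lesssim\ell$. Apart from three parallel monopole lines, every remaining integrand decays at least like $r^{-4}$. By (18), replacing $W$ by $\mathsf w$ in such a term costs
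$$\lesssim\ell^Cz^2\int_1^\infty r^{-2}\min(1,\kappa r)\,dr\approx0.$$

The two-line graphs thus give $\frac14\int dy\iint\tilde{\mathsf m}'_0\tilde{\mathsf m}'_y\mathsf w^2$, where $\tilde{\mathsf m}'_y$ is $\tilde{\mathsf m}_y$ minus $q$ times the unit mass at $\delta_y$. Expand the product of the two measures and use
$$\lim_{r\to\infty}\int_{|y|\le r}\big[w(y-x)w(y-x')-w(y)^2\big]dy=\int_k\big(\cos k(x-x')-1\big)\hat w^2 .$$
This shows that the two-line graphs and the last two terms of (19) add up to
$$\lim_{r\to\infty}\Big\{\frac14\int_{|y|\le r}dy\iint\tilde{\mathsf m}_0\tilde{\mathsf m}_y\mathsf w^2-\pi\beta^2q^2r\Big\}.$$

The three monopole lines give $-\frac1{12}\beta^3q_3^2\int w_\kappa^3$. By (12) and (18),
$$\int w_\kappa^3=\int_{|y|\le\ell}w^3-4\pi(\ln3\kappa\ell+C_E)+O(\kappa\ell).$$
Since $w=v$ for $|y|\ge\ell$, the sum of all the terms is the stated expression. ∎

### 4.2 Scaled low-temperature expansion of the pressure

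In the Saha regime take $\ell=e^{\eta\beta|E_H|}$, which does not depend on $\gamma$. We write $O(z^{x-})$ for a bound $O(z^{x-\eta'})$ in which $\eta'\to0$ as $\eta\to0$.

At $\nu=0$, write $\mathcal B=2n+\sum_{N\ge2}B_N(\beta)n^N$, up to $O(z^\infty)$. Let $\rho_{\mathbf N}$ be the part of $q_0$ of degree $\mathbf N$, and put $\kappa_0^2=8\pi\beta n$.

The coefficient $B_2$ is the usual quantum second virial coefficient of a plasma [4]. Let $g_{ab}$ be the two-body Slater sum, including exchange, normalized to tend to 1 at infinity. Up to $O(z^\infty)$,
$$B_2=\lim_{r\to\infty}\Big\{\frac12\sum_{a,b\in\{p,e\}}\int_{|x|\le r}(g_{ab}-1)\,dx-4\pi\beta^2r\Big\}.$$
Indeed, the factors $e^{-\mathsf w}$ cancel between the two parts of (17). By Newton's theorem, the term linear in $\mathsf w$ is proportional to $\sum_ae_a=0$.

The other coefficients are governed by bound states. Let $\Sigma_{\mathbf N}$ be the lowest energy of two or more separate fragments. Let $E_{\mathbf N,j}$ be the internal eigenvalues, counted with multiplicity. Then
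$$\rho_{\mathbf N}=e^{\beta\mu\cdot\mathbf N}\Big[\Big(\frac{N_pm_p+N_em_e}{2\pi\beta}\Big)^{3/2}\sum_{E_{\mathbf N,j}<\Sigma_{\mathbf N}-\eta}e^{-\beta E_{\mathbf N,j}}+O\big(\ell^{3N}e^{-\beta(\Sigma_{\mathbf N}-\eta)}\big)\Big].\tag{20}$$

To see this, write $M_{\mathbf N}$ as $Z_{\mathbf N}$ plus products of smaller $Z$'s. Restrict the initial diameter to $C\ell$, which costs $O(z^\infty)$. After multiplication by $e^{-\mathsf w/2}$, the first term is a localized trace of $e^{-\beta H}$. The products have Hamiltonians bounded below by $\Sigma_{\mathbf N}-C/\ell$. The spectrum below $\Sigma_{\mathbf N}-\eta$ consists of finitely many exponentially localized states, by the HVZ theorem and [21]. The rest is bounded by comparison with $\beta_0$, as in Lemma 2.

That lemma also bounds the integral in (17), in degree $\mathbf N$, by $\lesssim\ell^{3N+C}z^Ne^{-\beta\Sigma_{\mathbf N}}$.

A cluster thus has relative weight $e^{-\beta\delta_{\mathbf N}}$, with $\delta_{\mathbf N}=E_{\mathbf N}+(N-1)|E_H|$. To obtain a short formula, we assume
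$$\delta_{\mathbf N}\ge\tfrac12|E_H|\quad(N\ge3),\qquad\delta_{\mathbf N}\ge\tfrac34|E_H|\quad(N\ge3,\ Q\neq0).\tag{G}$$
Given (S), these are finitely many conditions. The accepted binding energies satisfy them. Define $\varepsilon(\gamma)$, with $n=\gamma\rho^*$, by
$$\rho^*\varepsilon=\frac{\kappa_0^3}{12\pi}+\Big(B_2+2\pi\beta^3-\frac1{2\rho^*}\Big)n^2+\sum_{N\ge3}B_Nn^N+\frac{\beta\kappa_0}2\sum_{N\ge3}Q^2\rho_{\mathbf N}.\tag{21}$$
The sums are finite. Put $u=\gamma\varepsilon'/2$.

**Corollary 3.** *Assume (S) with $I=|E_H|$, and (G). In the Saha regime,*
$$\frac{\beta(P-P_{Saha})}{\rho^*}=\varepsilon-\frac{2+\gamma_S}{1+\gamma_S}\,u+\frac{2+\gamma_S}{(1+\gamma_S)^2}\,uu'-\Big[\frac2{\gamma_S(1+\gamma_S)}+\frac1{2(1+\gamma_S)^3}\Big]u^2+O(z^{3/2-}),\tag{22}$$
*where $\varepsilon$, $u$ and $u'$ are evaluated at $\gamma_S$.*

*Proof.* By (G) and Lemma 2, charged clusters with $N\ge2$ have weight $O(z^{7/4-})$. The function minimized in Theorem 2 is therefore
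$$2n\cosh\nu+\frac{\kappa_0^3}{12\pi}(\cosh\nu)^{3/2}+\text{const},$$
up to $O(z^{7/4-})$ in $C^1$. Its minimum differs from its value at $\nu=0$ by $O(z^{7/2-}/n)=O(z^{5/2-})$.

At $\nu=0$ we have $q_3=O(z^{7/4-})$, $q_4=2n+O(z^{7/4-})$ and
$$q_2=2n+\sum_{N\ge3}Q^2\rho_{\mathbf N}+O(z^{2-}).$$
Expanding $\kappa^3$ gives
$$\beta P/\rho^*=2\gamma+\gamma^2/2+\varepsilon+O(z^{3/2-}).\tag{23}$$

This estimate may be differentiated. By the implicit function theorem, all derivatives of $\min_\nu\mathcal P$ in $\ln z$ are $\lesssim z$. Since $\beta P$ is convex in $\ln z$, Theorem 1 shows that its one-sided derivatives agree with that of $\min_\nu\mathcal P$ up to $O(z^{\omega/2})$. The difference between $\min_\nu\mathcal P$ and $\rho^*(2\gamma+\gamma^2/2+\varepsilon)$ is $O(z^{5/2-})$, and all its derivatives are $O(z^{1-})$. The Landau–Kolmogorov interpolation inequality, at high order, bounds its first derivative by $O(z^{5/2-})$. Hence
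$$\rho/\rho^*=\gamma+\gamma^2/2+u+O(z^{3/2-}).$$

By (20) and (G), $\varepsilon$ and its derivatives are $O(z^{1/2-})$. Inversion to second order gives
$$\gamma=\gamma_S-\frac u{1+\gamma_S}+\frac{uu'}{(1+\gamma_S)^2}-\frac{u^2}{2(1+\gamma_S)^3}+O(z^{3/2-}).$$
Substitution in (23) yields (22). ∎

To order the terms, we use the accepted ground-state energies of $H$, $H^-$, $H_2^+$, $H_2$ and $H_3^+$. They are $-13.60$, $-14.35$, $-16.25$, $-31.68$ and $-36.0$ eV. These values are input to the table below and are not part of the proof. With them, and the accepted energies of larger clusters, only the following terms of (21) exceed the remainder:
$$\varepsilon=\alpha_{3/2}\gamma^{3/2}+\alpha_2\gamma^2+\alpha_3\gamma^3+\alpha_{7/2}\gamma^{7/2}+\alpha_4\gamma^4+\alpha_5\gamma^5.$$
Formula (22) then contains the following corrections.

| $k$ | Coefficient | Origin | Decay rate (eV) |
|---|---|---|---|
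| 1 | $\alpha_{3/2}$ | Debye screening | 6.80 |
| 2 | $\alpha_4$ | $H_2$ and pairs of atoms | 9.12 |
| 3 | $\alpha_2$ | excited atoms and pairs of charges | 10.20 |
| 4 | $\alpha_3$ | $H_2^+$, $H^-$ and atom–charge pairs | 10.95 |
| 5 | $\alpha_{3/2}^2$ | screening at second order | 13.60 |
| **6** | $\alpha_{3/2}\alpha_4$ | screening coupled to molecules | 15.92 |
| **7** | $\alpha_{3/2}\alpha_2$ | screening coupled to excited atoms | 17.00 |
| **8** | $\alpha_{7/2}$, $\alpha_{3/2}\alpha_3$ | screening of and by ions | 17.75 |
| **9** | $\alpha_4^2$ | molecules at second order | 18.24 |
| **10** | $\alpha_5$ | $H_3^+$ | 18.4 |
| **11** | $\alpha_4\alpha_2$ | molecules coupled to excited atoms | 19.32 |
| **12** | $\alpha_4\alpha_3$ | molecules coupled to ions | 20.07 |
| | remainder | | any rate below 20.40 |

The first five rows have the decay rates, and the behaviours at small and large $\rho/\rho^*$, listed in [1]. The last seven go beyond [1, 2].

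### 4.3 Isotherms

At fixed temperature, (S) holds for large $I$, and a cluster of $N$ particles has weight $O(z^{N-})$. The argument of Corollary 3 then applies without any hypothesis. It gives
$$\beta P=2n+\frac{\kappa_0^3}{12\pi}+(B_2+2\pi\beta^3)n^2+O(n^{5/2-}),$$
together with the differentiated formula for $\rho$. When $n$ is eliminated, the second-order Debye term cancels $2\pi\beta^3n^2$.

**Corollary 4.** *For every $\beta>0$ and $\eta>0$, as $\rho\to0$,*
$$\beta P=2\rho-\frac{(8\pi\beta\rho)^{3/2}}{24\pi}-B_2\rho^2+O(\rho^{5/2-\eta}).$$

This proves the Debye–Hückel law and Ebeling's second virial term [4] for quantum hydrogen.

## 5 Scope of the results

In the Saha regime, Theorems 1 and 2 rest on the same hypothesis as the leading-order theorem of [9]. Condition (G) serves only to shorten the formula for the equation of state.

Theorem 1 holds to all orders, but its graphs contain auxiliary lengths. We have reduced them to products of functions of $\rho/\rho^*$ and of $\beta$ only up to the rate $\frac32|E_H|$. The coefficients $B_N$ with $N\ge3$ use our own subtraction scheme (17), which we have not matched term by term with the truncated traces of [2].

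The new terms could presumably also be extracted from the formal series of [3]. Those series, however, give no control of the remainder. Our constants are not explicit, so the theorems do not fix a numerical domain of validity.
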